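# Uniqueness for the Hermitian Monge–Ampère equation holds on surfaces and fails in higher dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** On any compact Hermitian surface, a bounded solution of the complex Monge–Ampère equation is unique up to a constant, with no assumption on the right-hand side. We prove this together with stability estimates that need no lower bound on the density. In contrast, every compact complex manifold of dimension at least four, and every projective threefold, carries a Hermitian metric for which uniqueness fails, even for smooth solutions and a smooth density that is positive almost everywhere. We also prove two uniqueness criteria valid in all dimensions.

## 1. Introduction

Let $(X,\omega)$ be a compact connected Hermitian manifold of dimension $n$. Write $dd^c=i\partial\bar\partial$ and $\omega_u=\omega+dd^cu$. Let $\mathcal P$ be the set of bounded $\omega$-psh functions. All $L^p$ norms refer to the probability measure proportional to $\omega^n$. We study
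$$\omega_u^n=c\,\mu,\qquad u\in\mathcal P,\quad \sup_Xu=0,\quad c>0. \tag{1}$$

### Known results

Dinew and Kołodziej [DK] proved an $L^\infty$ estimate for measures *dominated by capacity*. This means
$$\mu(E)\le A\,\mathrm{cap}(E)\big/h\big(\mathrm{cap}(E)^{-1/n}\big)$$
for an increasing $h$ with $\int_1^\infty y^{-1}h(y)^{-1/n}dy<\infty$. It includes all $L^p$ densities with $p>1$. For densities dominated by capacity they also solved (1), assuming $v_-(\omega)=v_+(\omega)$, where
$$v_-(\omega)=\inf_{u\in\mathcal P}\int_X\omega_u^n,\qquad v_+(\omega)=\sup_{u\in\mathcal P}\int_X\omega_u^n .$$

Kołodziej and Nguyen [KN1, KN3] removed this assumption: for every $\omega$ and every nonzero $\mu$ dominated by capacity, (1) has a continuous solution. The constant $c$ is unique [Ng, GL3]. The estimates have since been extended to degenerate reference forms [GL3, DZZ].

Much less is known about the uniqueness of $u$. When $v_-=v_+$, the Kähler arguments apply. For general $\omega$, uniqueness was proved for smooth positive densities by Tosatti and Weinkove [TW], and for $L^p$ densities with $f\ge c_0>0$ by Kołodziej and Nguyen [KN2]. Under the same lower bound, Lu, Phung and Tô [LPT] proved $\|u-v\|_\infty\le C(c_0)\|f-g\|_p^{1/n}$. To my knowledge these are the best available results. Uniqueness of weak solutions is already discussed in [DK, §6], and it is recorded as open in [KN4] and [LP].

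### New results

For measures $a\sigma$ and $b\sigma$, the Hellinger distance is given by $d_H(a\sigma,b\sigma)^2=\int(\sqrt a-\sqrt b)^2\sigma$. It does not depend on the choice of $\sigma$.

**Theorem A.** *Let $n=2$ and $u,v\in\mathcal P$.*

*(i) If $\operatorname{osc}u,\operatorname{osc}v\le M$, then*
$$\inf_{t\in\mathbb R}\|u-v-t\|_1\le C(X,\omega)\sqrt{1+M}\;d_H(\omega_u^2,\omega_v^2).$$
*In particular, $\omega_u^2=\omega_v^2$ implies that $u-v$ is constant.*

*(ii) If $\omega_u^2=f\omega^2$ and $\omega_v^2=g\omega^2$, with $p>1$ and $\|f\|_p,\|g\|_p\le N$, then for $C=C(X,\omega,p,N)$,*
$$\operatorname{osc}(u-v)\le C\|\sqrt f-\sqrt g\|_{2p}\le C\|f-g\|_p^{1/2}.$$

So on every Hermitian surface, (1) has **exactly one** solution $(u,c)$ for each nonzero measure dominated by capacity. The restriction on the dimension is sharp.

**Theorem B.** *Let $X$ be any compact connected complex manifold of dimension $n\ge4$, or a compact connected threefold covered by four Stein open sets (for instance a projective threefold). Then there are a Hermitian metric $\omega$ and smooth $\omega$-psh functions $u,v$ such that*
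$$\omega_u^n=\omega_v^n=f\omega^n,\qquad u-v\text{ is not constant}.$$
*The density $f$ is smooth and vanishes exactly on a smooth real hypersurface.*

The potentials $(1-s)u$ and $(1-s)v$ have smooth positive densities, which both tend to $f$ in $C^\infty$ as $s\downarrow0$. Hence for $n\ge3$ the dependence on $c_0$ in [KN2, LPT] cannot be removed.

Both known sufficient conditions can nevertheless be weakened.

**Theorem C.** *Let $n$ be arbitrary, and let $u,v\in\mathcal P$ satisfy $\omega_u^n=\omega_v^n=\mu$. Then $u-v$ is constant in each of the following cases.*

*(a) $\mu(X)<2v_-(\omega)$.*

*(b) $\mu=f\omega^n$ with $f\in L^p$, $p>1$, and there is a connected open set $\Omega$ such that $f=0$ a.e. outside $\Omega$ and $f$ is locally bounded away from zero in $\Omega$.*

Part (a) relaxes $v_+=v_-$ to $v_+<2v_-$. Part (b) covers every continuous $f$ for which $\{f>0\}$ is connected.

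I do not know whether Theorem B holds on every compact threefold.

## 2. Tools

We freely use $L^1$ compactness of normalized quasi-psh functions, the Chern–Levine–Nirenberg (CLN) inequalities, and the Bedford–Taylor convergence and plurifine locality theorems [BT, DK]. Every $\varphi\in\mathcal P$ is a decreasing limit of smooth $\varphi_j$ with $\omega_{\varphi_j}>0$ [De]. This justifies our integrations by parts. We also use the following facts.

**(F1) Domination** [Ng], [GL3, §1.2]. If $u,v\in\mathcal P$, $0\le c<1$ and $\omega_u^n\le c\,\omega_v^n$ on $\{u<v\}$, then $u\ge v$. Consequently $\omega_u^n\le c\,\omega_v^n$ cannot hold on all of $X$, and $e^{-u}\omega_u^n=e^{-v}\omega_v^n$ implies $u=v$.

**(F2) Envelopes** [GL3, Lemma 1.2, Theorem 1.8]. Let $h$ be a difference of bounded quasi-psh functions, and let $P(h)$ be its largest $\omega$-psh minorant. Then $\omega_{P(h)}^n$ is carried by $\{P(h)=h\}$. If $\phi\le u$ are in $\mathcal P$, then $\omega_\phi^n\le\omega_u^n$ on $\{\phi=u\}$.

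**(F3) Mixed inequality** [Di]. Let $T_i=\alpha_i+dd^cu_i\ge0$ on an open set, with $\alpha_i$ Hermitian and $u_i$ bounded and quasi-psh. Suppose $T_1^n\ge a\mu$ and $T_2^n\ge b\mu$, where $\mu$ vanishes on pluripolar sets. Then
$$T_1^k\wedge T_2^{n-k}\ge a^{k/n}b^{1-k/n}\mu .$$
Dinew proves this for closed $\alpha_i$. In general, on small balls replace $\alpha_i$ by a constant form between $\alpha_i$ and $(1+\varepsilon)\alpha_i$, and let $\varepsilon\to0$.

**(F4) Uniform bounds** [DK], [KN1], [GL3, proof of Theorem 2.1]. Let $p>1$. If $u\in\mathcal P$ and $\omega_u^n=f\omega^n$, then $\operatorname{osc}u$ is bounded in terms of an upper bound for $\|f\|_p$. Moreover, there is $m_p>0$ such that for each $F\ge0$ with $\|F\|_p\le1$, some $\rho\in\mathcal P$ satisfies $-1\le\rho\le0$ and $\omega_\rho^n\ge m_pF\omega^n$.

**(F5) Smooth solutions** [Ch]. For every smooth positive volume form $\sigma$ there is a smooth $u$ with $\omega_u>0$ and $\omega_u^n=e^u\sigma$.

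## 3. Surfaces: proof of Theorem A

In this section $n=2$. For $\varphi\in\mathcal P$, Stokes' theorem and $L^1$ compactness give
$$\int\omega_\varphi^2=\int\omega^2+2\int(\varphi-\sup\varphi)\,dd^c\omega\le C(X,\omega). \tag{2}$$

### 3.1. The linearized equation

The main point is the following estimate, which does not depend on the ellipticity constants of $\theta$.

**Lemma 1.** *Let $\varphi$ be smooth, with $\theta=\omega_\varphi>0$ and $\operatorname{osc}\varphi\le M$. For every smooth $w$ with $\int w\,\omega^2=0$,*
$$\|w\|_1^2\le C(X,\omega)(1+M)\int\Big(\frac{dd^cw\wedge\theta}{\theta^2}\Big)^2\theta^2 .$$

*Proof.* Let $\nu=\zeta\omega^2$, where $\zeta$ is smooth, $|\zeta|\le2$ and $\int\nu=0$. It suffices to find a smooth $G$ with
$$dd^c(G\theta)=\nu,\qquad I:=\int G^2\theta^2\le C(1+M).$$
Indeed, then $\int w\nu=\int G\,dd^cw\wedge\theta$, and the lemma follows from Cauchy–Schwarz and duality.

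For any Hermitian metric $\alpha$, the elliptic operator $k\mapsto dd^ck\wedge\alpha$ has only constants in its kernel. So $\nu$ lies in the range of its adjoint $k\mapsto dd^c(k\alpha)$. Taking $\alpha=\omega$ and using elliptic estimates, we get a real $(1,1)$-form $\eta$ with
$$dd^c\eta=\nu,\qquad -C\omega\le\eta\le C\omega .$$
Taking $\alpha=\theta$, we get $G$ with $dd^c(G\theta)=\nu$.

By Gauduchon's theorem [Ga] there is $G_0>0$ such that $\hat\theta=G_0\theta$ is $dd^c$-closed. After adding a multiple of $G_0$ to $G$, the $dd^c$-closed form $\gamma=G\theta-\eta$ satisfies $\int\gamma\wedge\hat\theta=0$.

We now use Buchdahl's index argument [Bu]. The last condition allows us to solve $(\gamma+dd^c\psi)\wedge\hat\theta=0$. A primitive real $(1,1)$-form has nonpositive square, so
$$\int\gamma^2=\int(\gamma+dd^c\psi)^2\le0 .$$
Expanding gives
$$I\le2\int G\theta\wedge\eta-\int\eta^2\le C\int|G|\,\theta\wedge\omega+C. \tag{3}$$

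The operator $k\mapsto dd^c(k\hat\theta)$ has no term of order zero. Hence
$$dd^c(\chi(k)\hat\theta)\ge\chi'(k)\,dd^c(k\hat\theta)$$
for smooth convex $\chi$. Take $k=G/G_0$ and $\chi(k)=\sqrt{k^2+\varepsilon}$, and let $\varepsilon\to0$. This gives $dd^c(|G|\theta)\ge-|\nu|$. Testing against $\varphi-\inf\varphi$, which takes values in $[0,M]$, and using (2), we obtain
$$\int|G|\,\theta\wedge\omega=\int|G|\,\theta^2-\int|G|\,\theta\wedge dd^c\varphi\le C\sqrt I+CM .$$
Together with (3), this yields $I\le C(1+M)$. ∎

Suppose that $u,v$ are smooth and $\omega_u,\omega_v>0$. Put $\theta=\omega_{(u+v)/2}$, $\omega_u^2=a\theta^2$ and $\omega_v^2=b\theta^2$. Then $a+b\le4$, and
$$2\,dd^c(u-v)\wedge\theta=(a-b)\theta^2,\qquad (a-b)^2\le8(\sqrt a-\sqrt b)^2 .$$
So Lemma 1 proves Theorem A(i) in this case.

### 3.2. Approximation

Let $\mathcal P_R$ be the set of quasi-psh $\psi$ with $|\psi|\le R$ and $dd^c\psi\ge-R\omega$. For smooth $\chi$, expressing products through squares of nonnegative quasi-psh functions shows that $\chi\mathcal P_R\subset\mathcal P_{R'}-\mathcal P_{R'}$ for some $R'$.

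**Lemma 2.** *Let $\phi_j,\phi\in\mathcal P$ be uniformly bounded, with $\phi_j\to\phi$ in $L^1$ and*
$$\int|\phi_j-\phi|\,(\omega_{\phi_j}^2+\omega_\phi^2)\to0 .$$
*Then for each $R$ we have $\int\psi\,\omega_{\phi_j}^2\to\int\psi\,\omega_\phi^2$, uniformly for $\psi\in\mathcal P_R$.*

*Proof.* Put $h=\phi_j-\phi$ and $T=\omega_{\phi_j}+\omega_\phi$, so that $dT=2d\omega$. Then
$$\int dh\wedge d^ch\wedge T=\int h^2\,dd^c\omega-\int h\,(\omega_{\phi_j}^2-\omega_\phi^2)\to0 .$$
Also
$$\int\psi\,(\omega_{\phi_j}^2-\omega_\phi^2)=-\int d\psi\wedge d^ch\wedge T+2\int\psi\,d^ch\wedge d\omega .$$
The first term on the right tends to zero uniformly, by Cauchy–Schwarz and CLN. So does the second, because $L^1$ convergence of $\omega$-psh functions implies $L^1$ convergence of their gradients. ∎

By the Bedford–Taylor theorem, Lemma 2 applies to smooth decreasing approximations of any $\phi\in\mathcal P$. Hence $\psi\mapsto\int\psi\,\omega_\phi^2$ is $L^1$-continuous on $\mathcal P_R$, being a uniform limit of continuous functionals. Since $|\psi-\psi'|=2\max(\psi,\psi')-\psi-\psi'$, it follows that
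$$\text{convergence in }L^1\text{ within }\mathcal P_R\text{ implies convergence in }L^1(\omega_\phi^2). \tag{4}$$

*Proof of Theorem A(i).* As in [LPT], we regularize by solving an auxiliary equation. Normalize $-M\le u,v\le0$. Put $\varphi=(u+v)/2$ and $\sigma=\omega_\varphi^2$. We can write
$$\omega_u^2=e^uA\sigma,\qquad\omega_v^2=e^vB\sigma,\qquad0\le A,B\le4e^M .$$
Choose smooth functions $0<A_j,B_j\le5e^M$ converging to $A,B$ in $L^1(\sigma)$. By Lemma 2, there are smooth $\varphi_j$ with $-M\le\varphi_j\le1$ and $\omega_{\varphi_j}>0$ such that $\sigma_j=\omega_{\varphi_j}^2$ satisfies
$$\Big|\int\chi\psi\,(\sigma_j-\sigma)\Big|\le\frac1j\qquad\text{for }\psi\in\mathcal P_j,\ \ \chi\in\{A_j,B_j,\sqrt{A_jB_j}\}. \tag{5}$$
By (F5), solve
$$\omega_{u_j}^2=e^{u_j}A_j\sigma_j,\qquad\omega_{v_j}^2=e^{v_j}B_j\sigma_j .$$

*The $u_j$ are uniformly bounded.* At a minimum of $u_j-\varphi_j$ we have $e^{u_j}A_j\ge1$. Therefore $u_j\ge-2M-3$ on $X$. By (5) and (F1), the masses $a_j=\int A_j\sigma_j$ converge to $\int A\sigma>0$. By CLN, $\int(\sup u_j-u_j)A_j\sigma_j\le C'$. Jensen's inequality and (2) then give $a_j\exp(\sup u_j-C'/a_j)\le C$, which bounds $\sup u_j$.

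*The $u_j$ converge to $u$.* Suppose a subsequence converges in $L^1$ to $u'\in\mathcal P$. By (4), it also converges in $L^1(\sigma)$ and in $L^1(\omega_{u'}^2)$. For a fixed smooth $\zeta$, the functions $|u_j-u'|$ and $\zeta e^{u_j}$ lie in $\mathcal P_R-\mathcal P_R$ with $R$ independent of $j$. So (5) gives
$$\int|u_j-u'|\,\omega_{u_j}^2\to0,\qquad\int\zeta\,\omega_{u_j}^2\to\int\zeta e^{u'}A\sigma .$$
By Lemma 2, $\omega_{u'}^2=e^{u'}A\sigma$. Hence $u'=u$ by (F1). Thus $u_j\to u$, and likewise $v_j\to v$, both in $L^1$ and in $L^1(\sigma)$.

*Conclusion.* By Hartogs' lemma, $u_j$ and $v_j$ have oscillation at most $2M+4$ for large $j$. By (5),
$$d_H(\omega_{u_j}^2,\omega_{v_j}^2)^2=\int\Big(e^{u_j}A_j+e^{v_j}B_j-2e^{(u_j+v_j)/2}\sqrt{A_jB_j}\Big)\sigma_j\longrightarrow d_H(\omega_u^2,\omega_v^2)^2 .$$
Apply the smooth case to $u_j,v_j$ and let $j\to\infty$. ∎

### 3.3. Proof of Theorem A(ii)

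We use a variant of Kołodziej's perturbation argument (compare [LPT]). Put $\delta=\|\sqrt f-\sqrt g\|_{2p}$. By (i) we may assume $\delta>0$. By (F4), the oscillations of $u$ and $v$ are bounded by a uniform $M$. By (i), after adding a constant to $u$, we have $\|u-v\|_1\le C\delta$. So the set $E=\{u<v-t\delta\}$ has volume at most $C/t$.

Fix $1<q<p$, put $m=m_q$, and define $F$ by
$$\sqrt F=\frac2{\sqrt m}\,\mathbf 1_E\sqrt g+\frac{|\sqrt f-\sqrt g|}{2\delta}.$$
By Hölder's inequality, $\|F\|_q\le1$ for a large uniform $t$. Take $\rho$ from (F4), and put $\varepsilon=4\delta/\sqrt m$. If $\varepsilon\ge1$, the estimate follows from the oscillation bound. Otherwise set
$$\phi=(1-\varepsilon)v+\varepsilon(\rho+\inf v),\qquad\text{so that}\quad v-\varepsilon(M+1)\le\phi\le v .$$
By (F3), on $E$ the square root of the density of $\omega_\phi^2$ is at least
$$(1-\varepsilon)\sqrt g+\varepsilon\sqrt{mF}=(1+\varepsilon)\sqrt g+2|\sqrt f-\sqrt g|\ge(1+\varepsilon)\sqrt f .$$
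Thus $\omega_u^2\le(1+\varepsilon)^{-2}\omega_\phi^2$ on $\{u<\phi-t\delta\}\subset E$. By (F1), $u\ge\phi-t\delta\ge v-C\delta$. Exchanging $u$ and $v$ proves the first inequality. The second follows from $|\sqrt f-\sqrt g|^2\le|f-g|$. ∎

## 4. Non-uniqueness: proof of Theorem B

Compactness of the unit sphere bundle gives the following fact.

**(P)** If $\theta\ge0$ is a smooth form and $dd^c\rho$ is positive definite on $\ker\theta$ at every point, then $\theta+\varepsilon\,dd^c\rho>0$ for small $\varepsilon>0$.

### 4.1. An explicit example on $\mathbb P^3$

This example already disproves uniqueness. Away from two disjoint lines, put
$$t=\log\frac{|z_0|^2+|z_1|^2}{|z_2|^2+|z_3|^2},\qquad\gamma=dt\wedge d^ct,$$
$$\alpha=dd^c\log(|z_0|^2+|z_1|^2),\qquad\beta=dd^c\log(|z_2|^2+|z_3|^2).$$
These forms are semipositive of rank one. They satisfy $\alpha\wedge\beta\wedge\gamma>0$ and $dd^ct=\alpha-\beta$.

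Let $a=(1-t)^2$ and $b=(1+t)^2$. For $|t|<1$ and a small $s>0$, put
$$p=s\,e^{-2/(1-t^2)},\qquad c=1-\frac{p^2}{ab}.$$
For $|t|\ge1$ put $p=0$ and $c=1$. Let $\theta=a\alpha+b\beta+c\gamma$ on $\{|t|\le2\}$, and extend it as a positive form to the rest of $\mathbb P^3$. The function $w=\int_{-1}^tp$ is smooth and nonconstant on $\mathbb P^3$, and locally constant for $|t|>1$. On $\{|t|\le2\}$, for small $s$,
$$\theta\pm dd^cw=(a\pm p)\alpha+(b\mp p)\beta+(c\pm p')\gamma\ge0 .$$
Since $p'=-4tp/(ab)$ on $(-1,1)$ and $b-a=4t$,
$$(a+p)(b-p)(c+p')-(a-p)(b+p)(c-p')=2\big[(ab-p^2)p'+(b-a)pc\big]=0 .$$
So $(\theta+dd^cw)^3=(\theta-dd^cw)^3$ everywhere.

Take a smooth $\rho$ equal to $t^2$ on $\{|t|\le2\}$. There $dd^c\rho=2t(\alpha-\beta)+2\gamma$, which is positive on $\ker\theta$ at $t=\pm1$. By (P), $\omega=\theta+\varepsilon\,dd^c\rho$ is a Hermitian metric. The two $\omega$-psh functions $-\varepsilon\rho\pm w$ have the same Monge–Ampère measure.

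### 4.2. The general construction

Fix a background Hermitian metric $\omega_X$. A *concave domain* is a nonempty set $K=\{\phi\le0\}$, where $0$ is a regular value of $\phi\in C^\infty(X)$, such that $dd^c\phi$ has a negative direction in $\ker\partial\phi$ at every point of $\partial K$. This condition does not depend on the defining function.

**Proposition 3.** *If $X$ contains two disjoint concave domains $K_0,K_1$, then the conclusion of Theorem B holds.*

*Proof.* We first construct a nonconstant harmonic function for a degenerate metric. An algebraic identity then converts it into two solutions of the nonlinear equation.

**Step 1: the function $w$.** Let $\Omega=X\setminus(K_0\cup K_1)$. Add to $K_i$ each component of $\Omega$ whose whole boundary lies in $K_i$. The new sets are still disjoint concave domains. Since $X$ is connected, $\Omega$ remains nonempty, and each of its components now touches both $K_0$ and $K_1$.

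Solve $\operatorname{tr}_{\omega_X}dd^ch=0$ in $\Omega$, with $h=i$ on $\partial K_i$. By the maximum principle and the Hopf lemma, $0<h<1$ in $\Omega$ and $dh\ne0$ on $\Sigma=\partial\Omega$. Extend $h$ smoothly across $\Sigma$. Then $h$ and $1-h$ are local defining functions of $K_0$ and $K_1$. Choose $\varepsilon_0$ so small that $dd^ch$ has a negative direction where $0\le h\le2\varepsilon_0$, and a positive direction where $1-2\varepsilon_0\le h\le1$.

Choose a smooth $\chi$ on $[0,1]$ with $\chi(0)=0$ and $\chi'(t)=\chi'(1-t)$. We require $\chi'$ to be nondecreasing on $[0,\frac12]$, equal to $e^{-1/t^2}$ near $0$, and equal to $1$ on $[\varepsilon_0,\frac12]$. Put $w=\chi(h)$ on $\Omega$ and $w=\chi(i)$ on $K_i$. Then $w$ is smooth and nonconstant. On $\Omega$,
$$dd^cw=\chi'(h)Q,\qquad Q=dd^ch+\frac{\chi''(h)}{\chi'(h)}\,dh\wedge d^ch .$$

**Step 2: a metric degenerating along $\Sigma$.** We work near $\partial K_0$. The construction near $\partial K_1$ is the same, with $1-h$ in place of $h$.

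Split $T^{1,0}X=\mathcal H\oplus\mathbb C\nu$ orthogonally, where $\mathcal H=\ker\partial h$ and $|\nu|=1$. Let $L$ be the Hermitian endomorphism of $\mathcal H$ that represents $dd^ch|_{\mathcal H}$. Near $\partial K_0$, its least eigenvalue is at most $-c$ for some constant $c>0$.

Let $k(t)=e^{-1/t}$ for $t>0$ and $k(t)=0$ for $t\le0$. For small $h>0$ define
$$q(t,h)=\frac{k(h)}{k(t)+k(h)},\qquad\tau=-\operatorname{tr}\big(L\,q(L+c,h)\big).$$
The least eigenvalue of $L$ contributes at least $c$ to $\tau$. The other nonpositive eigenvalues contribute nonnegatively, and the positive ones contribute $O(k(h))$. Hence $c/2\le\tau\le C$ for small $h$.

We claim that each derivative of $\tau$ grows at most like a power of $1/h$. For $t\le0$ we have $q=1$. For $t>0$ we have $q=(1+e^y)^{-1}$ with $y=1/h-1/t$. So any derivative of $q$ of positive order is bounded by
$$Ce^{-|y|}(1+1/h+1/t)^N\le Ce^{-|y|}(1+2/h+|y|)^N\le C'h^{-N}$$
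for some $N$. These bounds pass to functions of $L$: cut off in $t$, and write the function as a Fourier integral of $e^{i\xi L}$. This proves the claim.

Now define the block diagonal Hermitian form
$$\theta=\big(k(L+c)+k(|h|)\,\mathrm{Id}\big)\oplus\lambda,\qquad
\lambda=\begin{cases}k(h)\,Q(\nu,\bar\nu)/\tau,&h>0,\\ k(|h|),&h\le0.\end{cases}$$
For small $h>0$ we have $\chi''/\chi'=2h^{-3}$, so $Q(\nu,\bar\nu)$ is comparable to $h^{-3}$. By the claim, $\lambda$ is smooth and vanishes to infinite order at $h=0$. So near $\partial K_0$ the form $\theta$ is smooth and satisfies $\theta\ge k(|h|)\,\omega_X$. For $h>0$,
$$\operatorname{tr}_\theta Q=-\frac\tau{k(h)}+\frac{Q(\nu,\bar\nu)}\lambda=0 .$$

On $\partial K_0$ we have $\ker\theta=E\oplus\mathbb C\nu$, where $L\le-c$ on $E$. For large $A$, the function $\rho=-h+Ah^2$ therefore has $dd^c\rho>0$ on this kernel. Define $\rho$ in the same way near $\partial K_1$, and extend it smoothly to $X$.

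**Step 3: extension of $\theta$.** Near each point of $\Omega$ there is a smooth metric for which $dd^cw$ has trace zero.

- Where $\varepsilon_0<h<1-\varepsilon_0$, take $\omega_X$.
- Where $0<h<2\varepsilon_0$, the form $Q$ has a negative direction and nonnegative $\omega_X$-trace, so it is indefinite. Locally choose inverse metrics $P_\pm$ with $\pm\langle P_\pm,Q\rangle>0$. Then $\langle P_+,Q\rangle P_--\langle P_-,Q\rangle P_+$ is an inverse metric that annihilates $Q$.
- The region $1-2\varepsilon_0<h<1$ is symmetric.

The trace condition is linear in the inverse metric. So we can patch these inverse metrics with the one from Step 2 by a partition of unity, without changing $\theta$ near $\Sigma$. Extend $\theta$ as a positive form to the interiors of $K_0$ and $K_1$. We obtain a smooth $\theta\ge0$ on $X$ which degenerates exactly on $\Sigma$ and satisfies $\operatorname{tr}_\theta dd^cw=0$ off $\Sigma$.

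**Step 4: the nonlinear equation.** On $\Omega$ let $B=\theta^{-1}dd^cw$. This endomorphism is $\theta$-self-adjoint and has trace zero. Near $\partial K_0$, each derivative of $\theta^{-1}$ is $O(e^{C/h})$ for some $C$, while each derivative of $dd^cw$ is $O(e^{-1/(2h^2)})$. The same holds near $\partial K_1$ with $1-h$. So $B$ extends smoothly by zero to $X$. After multiplying $w$ by a small constant, we may assume $|B|_{\omega_X}<1$.

The function $\mathrm T(x)=x/(e^x-1)$ is analytic for $|x|<2\pi$ and positive on $\mathbb R$. It satisfies $\mathrm T(x)+x=\mathrm T(x)e^x$. Therefore
$$\theta_0:=\theta\,\mathrm T(B)\qquad\text{and}\qquad\theta_0+dd^cw=\theta\,\mathrm T(B)\,e^B$$
are smooth semipositive forms. They are positive off $\Sigma$ and equal to $\theta$ on $\Sigma$. Since $\det e^B=e^{\operatorname{tr}B}=1$,
$$(\theta_0+dd^cw)^n=\theta_0^n .$$
By (P), $\omega=\theta_0+\varepsilon\,dd^c\rho$ is Hermitian for small $\varepsilon$. Take $u=-\varepsilon\rho$ and $v=u+w$. ∎

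### 4.3. Finding two concave domains

**Lemma 4.** *If a compact set $Y\subset X$ is covered by at most $n-1$ Stein open sets $U_j$, then some concave domain is disjoint from $Y$.*

*Proof.* Let $\psi_j$ be a smooth strictly psh exhaustion of $U_j$. With $k$ as above, put $\phi=\sum_jk(R-\psi_j)$, each term extended by zero. For large $R$ we have $\phi>0$ on $Y$.

At a point where $\phi>0$, choose $\xi\ne0$ annihilated by all the $\partial\psi_j$ defined there. This is possible because there are at most $n-1$ of them. Then $\partial\phi(\xi)=0$ and
$$dd^c\phi(\xi,\bar\xi)=-\sum_jk'(R-\psi_j)\,dd^c\psi_j(\xi,\bar\xi)<0 .$$
In particular, the minimum of $\phi$ on $X$ is $0$. So $\{\phi\le\varepsilon\}$ is the required domain, for any sufficiently small regular value $\varepsilon>0$. ∎

This settles the case $n=3$. Suppose $X=U_1\cup\dots\cup U_4$ with each $U_j$ Stein. Apply Lemma 4 to $X\setminus(U_3\cup U_4)$ to get $K_0\subset U_3\cup U_4$. Then apply it to $K_0$ to get $K_1$. A projective threefold has such a cover, by the complements of four hyperplane sections with no common point.

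For $n\ge4$ we need two more lemmas.

**Lemma 5.** *There are three Stein open sets in $X$ such that the complement of their union lies in a finite union of compact submanifolds without boundary, each of real codimension three.*

*Proof.* Take finitely many holomorphic charts $W_\alpha$ and compact sets $Y_\alpha\subset\operatorname{int}Y'_\alpha$, $Y'_\alpha\subset W_\alpha$, such that the interiors of the $Y_\alpha$ cover $X$. Let $x^\alpha_l$ be the real and imaginary parts of the coordinates. For a mesh $\delta>0$ and offsets $a=(a^\alpha_l)$, put
$$\Gamma_\alpha=\bigcup_l\{x^\alpha_l\in a^\alpha_l+\delta\mathbb Z\},\qquad Z=\bigcup_\alpha(\Gamma_\alpha\cap Y_\alpha).$$

For small $\delta$, independent of $a$, each component $D$ of $X\setminus Z$ lies in a grid cube. So it lies in a coordinate ball $B_D$ of diameter $O(\delta)$. We may assume that $B_D\subset Y'_\alpha$ whenever $B_D$ meets $Y_\alpha$.

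Remove $\Gamma_\alpha$ from $B_D$ for all these $\alpha$, and call the result $B_D^*$. It is Stein, because the functions $-\log|\sin(\pi(x_l^\alpha-a_l^\alpha)/\delta)|$ are psh on it and blow up along the removed hypersurfaces. Also $B_D^*$ misses $Z$, which contains $\partial D$. So $D\cap B_D^*$ is a union of components of $B_D^*$. Hence the disjoint union
$$U(a)=\bigcup_D(D\cap B_D^*)$$
is Stein. Its complement lies in $\bigcup_\alpha(\Gamma_\alpha\cap Y'_\alpha)$.

By Sard's theorem, for almost all $a,a',a''$, any three hypersurfaces, one from each of the three grid systems, meet transversally. The complement of $U(a)\cup U(a')\cup U(a'')$ then lies in finitely many compact subsets of submanifolds of codimension three. Each small piece of such a submanifold lies in an embedded $(2n-3)$-sphere, and finitely many pieces suffice. ∎

Call an open set $A=\{\psi<0\}$ *mean convex* if $0$ is a regular value of $\psi\in C^\infty(X)$ and the $\omega_X$-trace of $dd^c\psi$ on $\ker\partial\psi$ is positive along $\partial A$. The empty set is allowed. If $A\ne X$ is mean convex, then $X\setminus A$ is a concave domain.

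The next lemma adapts the bending construction of Gromov–Lawson and Lawson–Michelsohn [GrL, LM].

**Lemma 6.** *Let $A$ be mean convex, let $S$ be a compact submanifold without boundary of real codimension three, and let $x_0\notin\bar A\cup S$. Then there is a mean convex $A'\supset A\cup S$ with $x_0\notin\overline{A'}$.*

*Proof.* After subtracting a small positive constant from $\psi$, we may assume that $S$ is transverse to $\{\psi=0\}$. Let $r$ be the distance to $S$, and fix a small $r_0<r(x_0)$. We will take $A'=\{\Psi<0\}$, where $\Psi=\psi$ for $r\ge r_0$ and
$$\Psi=\psi-\int_r^{r_0}b(s)\,ds\qquad\text{for }r<r_0 .$$
Here $b\ge0$ is smooth on $(0,r_0]$, vanishes near $r_0$, and is not integrable at $0$. Thus $\Psi=-\infty$ on $S$. Truncating $\Psi$ smoothly from below does not affect $A'$.

*The basic inequality.* The Riemannian Hessian of $r$ is $\Pi/r+O(1)$. Here $\Pi$ is the orthogonal projection onto the two angular directions normal to $S$, and $\Pi\nabla r=0$.

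Let $V=\nabla\Psi=\nabla\psi+b\nabla r$. Then $|\Pi V|$ is bounded independently of $b$. On the other hand, $|(1-\Pi)V|$ has a positive lower bound in each of the cases
$$|\psi|\le\delta_0\qquad\text{or}\qquad b\ge b_1, \tag{6}$$
provided $\delta_0,r_0$ are small and $b_1$ is large. In the first case this follows from transversality. In the second it follows from $\langle V,\nabla r\rangle\ge1$.

Assume (6). Put $\mathbf n=V/|V|$ and $\mathcal H=\{\mathbf n,J\mathbf n\}^\perp$. Then
$$\operatorname{tr}_{\mathcal H}\Pi=2-|\Pi\mathbf n|^2-|\Pi J\mathbf n|^2\ge1-|\Pi\mathbf n|^2,$$
which has a positive lower bound. Up to a positive factor and a bounded error, $\operatorname{tr}_{\mathcal H}dd^cr$ is the trace of the Hessian of $r$ on $\mathcal H$. Moreover, $b\,\partial r=-\partial\psi$ on $\mathcal H$. So after shrinking $r_0$, there are constants $0<a<1<C$, independent of $b$, such that (6) implies
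$$\operatorname{tr}_{\mathcal H}dd^c\Psi\ge\operatorname{tr}_{\mathcal H}dd^c\psi+\frac{ab}r-C|b'|\min(1,b^{-2}). \tag{7}$$
The first term on the right is always at least $-C$. It is positive if $|\psi|\le\delta_0$ and $b\le b_0$, for $\delta_0$ and $b_0<b_1$ small. Enlarge $b_1$ so that $C/b_1^2\le a/2$.

*The choice of $b$.* Fix a cutoff $0\le\kappa\le1$, equal to $1$ on $[0,r_0/2]$ and to $0$ near $r_0$. For small $\varepsilon>0$ put
$$\gamma=\frac a{4C},\qquad r_\varepsilon=\Big(\frac\varepsilon{b_1}\Big)^{1/\gamma},\qquad b(r)=\varepsilon\,\kappa(r)\Big(r^{-\gamma}+\frac{\gamma\,r_\varepsilon^{1-\gamma}}r\Big).$$
Consider a point of $\{\Psi=0\}$ with $r\le r_0/2$.

- If $r\le r_\varepsilon$, then $b\ge b_1$ and $r|b'|\le b$.
- If $r\ge r_\varepsilon$, then $b\le2\varepsilon r^{-\gamma}$, so $|\psi|=O(\varepsilon)$. Also $r|b'|\le2\gamma b$.

In both cases (6) holds. So $d\Psi\ne0$, and (7) gives
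$$\operatorname{tr}_{\mathcal H}dd^c\Psi\ge\operatorname{tr}_{\mathcal H}dd^c\psi+\frac{ab}{2r}.$$
If $b\le b_0$, we are in the second case, and this is positive. If $b>b_0$, then $r=O(\varepsilon^{1/\gamma})$, so it is positive for small $\varepsilon$. Finally, on $\{r\ge r_0/2\}$ we have $\Psi\to\psi$ in $C^2$ as $\varepsilon\to0$, so mean convexity persists there. ∎

*Proof of Theorem B for $n\ge4$.* Take the three Stein sets and the submanifolds from Lemma 5. Choose a point $x_0$ on none of the submanifolds. Starting from the empty set, apply Lemma 6 to each submanifold in turn. We get a mean convex set $A\ne X$ that contains all of them.

The concave domain $K_0=X\setminus A$ is covered by three Stein open sets, and $3\le n-1$. Lemma 4 gives a concave domain $K_1$ disjoint from $K_0$. Proposition 3 finishes the proof. ∎

## 5. Proof of Theorem C

Put $w=u-v$, normalized by $\inf_Xw=0$. The next lemma uses the envelopes $P(bu-(b-1)v)$, as in [GL3].

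**Lemma 7.** *For every $\varepsilon>0$ there is $\psi\in\mathcal P$ with $\omega_\psi^n\le\mathbf 1_{\{w<\varepsilon\}}\mu$.*

*Proof.* For $b>1$ let $\psi=P(v+bw)$ and $D=\{\psi=v+bw\}$. The function $\phi=b^{-1}\psi+(1-b^{-1})v$ satisfies $\phi\le u$, with equality on $D$. By (F2), $\omega_\psi^n$ is carried by $D$, and
$$b^{-n}\omega_\psi^n\le\omega_\phi^n\le\mu\qquad\text{on }D .$$
So we can write $\omega_\psi^n=a\mu$. Then (F3) gives $b^{-1}a^{1/n}+1-b^{-1}\le1$ almost everywhere on $D$ with respect to $\mu$. Thus $\omega_\psi^n\le\mathbf 1_D\mu$.

The set $\{w<\varepsilon/2\}$ has positive volume, because an a.e. inequality between quasi-psh functions holds everywhere. On this set $\psi\le\sup v+b\varepsilon/2$. By $L^1$ compactness, $\sup_X\psi\le b\varepsilon/2+C_\varepsilon$, with $C_\varepsilon$ independent of $b$. Hence $w=(\psi-v)/b<\varepsilon$ on $D$ when $b$ is large. ∎

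*Proof of (a).* Lemma 7 gives $\mu(w<\varepsilon)\ge v_-(\omega)$. Exchanging $u$ and $v$ gives $\mu(w>\sup w-\varepsilon)\ge v_-(\omega)$. If $w$ is not constant, these two sets are disjoint for small $\varepsilon$. Then $\mu(X)\ge2v_-(\omega)$, a contradiction. ∎

*Proof of (b).* We first show that $\mu(w=0)>0$. Otherwise $\|\mathbf 1_{\{w<\varepsilon\}}f\|_p\le m_p/2$ for small $\varepsilon$. Lemma 7 and (F4) would then give $\psi,\rho\in\mathcal P$ with $\omega_\psi^n\le\frac12\omega_\rho^n$ on $X$, contradicting (F1).

Next we use the Laplacian mass of thin collars, an idea from [KN2]. Put
$$h_\varepsilon=(1-w/\varepsilon)_+,\qquad T=\sum_{k=0}^{n-1}\omega_u^k\wedge\omega_v^{n-1-k}.$$
We have $dd^cw\wedge T=0$. So $h_\varepsilon\,dd^ch_\varepsilon\wedge T=0$ by plurifine locality. Also $dd^cT$ is a finite signed measure, being a sum of Bedford–Taylor products wedged with smooth forms. Therefore
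$$\int dh_\varepsilon\wedge d^ch_\varepsilon\wedge\omega_u^{n-1}\le\int dh_\varepsilon\wedge d^ch_\varepsilon\wedge T=\frac12\int h_\varepsilon^2\,dd^cT\le C, \tag{8}$$
with $C$ independent of $\varepsilon$.

Let $\Theta$ be the absolutely continuous part of the current $\omega_u$. Local mollification, the Bedford–Taylor convergence theorem and Fatou's lemma show that the bound (8) also holds with $\Theta^{n-1}$ in place of $\omega_u^{n-1}$.

For each constant positive form $\alpha$ in a chart, (F3) gives
$$\Theta\wedge\alpha^{n-1}\ge(f\omega^n/\alpha^n)^{1/n}\alpha^n\quad\text{a.e.}$$
Optimizing over a countable dense set of such $\alpha$ yields $\Theta^n\ge f\omega^n$ a.e. Diagonalizing $\Theta$, we get
$$f\,|\nabla h_\varepsilon|^2\le C\,\operatorname{tr}_\omega\Theta\cdot\frac{dh_\varepsilon\wedge d^ch_\varepsilon\wedge\Theta^{n-1}}{\omega^n}\quad\text{a.e.}$$
The gradient of $h_\varepsilon$ vanishes a.e. outside $\{0<w<\varepsilon\}$. So by Cauchy–Schwarz,
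$$\int\sqrt f\,|\nabla h_\varepsilon|\,\omega^n\le C\Big(\int_{\{0<w<\varepsilon\}}\Theta\wedge\omega^{n-1}\Big)^{1/2}\longrightarrow0\qquad(\varepsilon\to0).$$

Since $h_\varepsilon\to\mathbf 1_{\{w=0\}}$ boundedly, this indicator function has zero distributional gradient in $\Omega$. The set $\Omega$ is connected and $\mu(w=0)>0$, so $w=0$ a.e. in $\Omega$. Thus $\omega_v^n$ vanishes on $\{v<u\}$. By (F1), $v\ge u$, and hence $w=0$. ∎
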